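# Multiplicative matrix means and the error exponents of composite quantum hypothesis testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the operator means of any number of matrices that respect direct sums and tensor products. They are exactly the limits of means obtained by spectral factorization of step functions on the circle. This solves, for every finite family of positive definite matrices, a domination problem posed by Frenkel, Mosonyi, Vrana and Weiner. We then use these means to give exact single-copy formulas for the error exponents of testing one finite set of quantum states against another. The Chernoff and Hoeffding exponents are mountain-pass values in the space of means, for arbitrary states. The Stein and strong converse exponents are obtained for faithful alternatives.

## 1. Introduction

Let $\mathbb P_d$ be the set of positive definite $d\times d$ matrices. Operations on tuples $A=(A_1,\dots,A_m)$ are performed entry by entry, and
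$$S_n(A)=A_1^{\otimes n}+\dots+A_m^{\otimes n}.$$
Call a family of maps $G:\mathbb P_d^m\to\mathbb P_d$, $d\ge1$, *multiplicative* if
$$G(UAU^*)=UG(A)U^*,\qquad G(A\oplus B)=G(A)\oplus G(B),\qquad G(A\otimes B)=G(A)\otimes G(B)$$
for all tuples $A,B$ and unitaries $U$. Call it a *multiplicative mean* if it is also monotone in each variable and satisfies $G(X^*AX)=X^*G(A)X$ for invertible $X$. Let $\mathcal M_m$ be the set of multiplicative means, with the topology of pointwise convergence. It contains the projections $\pi_j(A)=A_j$.

These are the multivariate means of Hiai, Seo and Wada [HSW] that respect $\oplus$ and $\otimes$. The tensor property is what turns an Ando–Hiai inequality into a log-majorization ([AH], [HSW, §7]). The set $\mathcal M_2$ consists of the geometric means
$$A\#_tB=A^{1/2}(A^{-1/2}BA^{-1/2})^tA^{1/2},\qquad 0\le t\le1 .$$
Finding their analogues for $m\ge3$ has been a central problem in the theory of operator means. The standard answers, such as the Ando–Li–Mathias mean [ALM] and the Karcher mean [LP], are limits of iterated two-variable means and belong to $\mathcal M_m$. Essentially this class was axiomatized by Bunth and Vrana [BV]. We determine all of its members.

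### 1.1 Previous results

**Means.** Frenkel, Mosonyi, Vrana and Weiner [FMVW] asked for a description of all $C\ge0$ such that
$$\operatorname{Tr}C^{\otimes n}T\le\max_j\operatorname{Tr}A_j^{\otimes n}T\qquad\text{for all }n\text{ and all }T\ge0.\tag{1.1}$$
They solved this problem for commuting families and for $m=2$. They deduced that the means $\#_t$ are the only multiplicative maps of two variables bounded by an arithmetic mean.

**Hypothesis testing.** Let $\rho=(\rho_1,\dots,\rho_k)$ and $\sigma=(\sigma_1,\dots,\sigma_l)$ be tuples of states (density matrices) on $\mathbb C^d$. A test $0\le T\le I$ on $n$ copies has errors
$$\alpha_n(T)=\max_i\operatorname{Tr}\rho_i^{\otimes n}(I-T),\qquad \beta_n(T)=\max_j\operatorname{Tr}\sigma_j^{\otimes n}T .$$
For $k=l=1$ all the optimal exponents are known: Stein [HP, ON], Chernoff and Hoeffding [NS, Ha, ANSV], and strong converse [MO].

For composite hypotheses the Stein exponent is a regularized relative entropy, that is, a limit over the number of copies [BBH]. Regularized formulas for tensor-stable convex hypotheses appear in [FH]. The worst pairwise exponent is in general the wrong answer, already for $k=1$ and $l=2$ [MSW]. Single-copy formulas were known only in special situations. Examples are pure states, the case where every $\rho_i$ commutes with every $\sigma_j$ [MSW], and the strong converse exponent when the $\sigma_j$ commute [BV]. In general only single-copy bounds were available [MSW, FMVW].

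### 1.2 New results

Let $c:\mathbb T\to\{1,\dots,m\}$ be a measurable colouring of the unit circle. By the Wiener–Masani theorem, $A_{c(\zeta)}=F(\zeta)^*F(\zeta)$ almost everywhere, where $F$ and $F^{-1}$ are bounded and holomorphic in the disc. Define the **Szegő mean**
$$G_c(A)=F(0)^*F(0).$$
This matrix is classical in prediction theory [WM] and in the interpolation of families of Hilbert spaces [CCRSW]. Our first theorem says that, up to limits, there are no other multiplicative means.

**Theorem A (classification).** *For a multiplicative $G$ the following are equivalent:*

1. *$G$ is a multiplicative mean.*
2. *$G(A)\le A_1+\dots+A_m$ for all $A$.*
3. *$G$ is the pointwise limit of a sequence of Szegő means.*

**Theorem B (domination).** *For $A\in\mathbb P_d^m$ and $C\ge0$ the following are equivalent:*

1. *Condition (1.1) holds.*
2. *$C^{\otimes n}\le S_n(A)$ for all $n$.*
3. *$C\le G(A)$ for some $G\in\mathcal M_m$.*

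Put $\bar G(A)=G(A^{\mathsf T})^{\mathsf T}$. For positive definite $\rho_i,\sigma_j$, not necessarily of trace one, and $G\in\mathcal M_{k+l}$, define
$$Q(G)=\operatorname{Tr}\big[G(\rho_1,\dots,\rho_k,I,\dots,I)\,\bar G(I,\dots,I,\sigma_1,\dots,\sigma_l)\big],$$
$$\Lambda(\rho,\sigma)=\sup_\gamma\ \min_{0\le t\le1}Q(\gamma_t).$$
The supremum is over *crossing paths*: continuous paths $\gamma$ in $\mathcal M_{k+l}$ from some $\pi_i$ with $i\le k$ to some $\pi_j$ with $j>k$. For semidefinite matrices, $\Lambda(\rho,\sigma)$ is the decreasing limit of $\Lambda(\rho+\varepsilon I,\sigma+\varepsilon I)$ as $\varepsilon\downarrow0$.

**Theorem C (Chernoff and Hoeffding exponents).** *For arbitrary positive semidefinite $\rho_i,\sigma_j$,*
$$\lim_{n\to\infty}\Big(\min_T\,[\alpha_n(T)+\beta_n(T)]\Big)^{1/n}=\Lambda(\rho,\sigma).$$
*Consequently, tests with $\alpha_n\le e^{-na+o(n)}$ and $\beta_n\le e^{-nb+o(n)}$ exist if and only if $\Lambda(e^a\rho,e^b\sigma)\le1$.*

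For $k=l=1$ we have $\Lambda=\min_t\operatorname{Tr}\rho^{1-t}\sigma^t$, which is the quantum Chernoff bound.

For $G\in\mathcal M_{1+l}$, let $\sigma_G=G(I,\sigma_1,\dots,\sigma_l)$. Let $\theta=\theta(G)\in[0,1]$ be the total weight of the last $l$ variables, so that $G(1,x,\dots,x)=x^\theta$. Write $D(\rho\|C)=\operatorname{Tr}\rho(\log\rho-\log C)$, and let $\|\cdot\|_p$ denote the Schatten norm.

**Theorem D (strong converse and Stein exponents).** *Let the $\rho_i$ be states and the $\sigma_j$ positive definite states. Put $s_n(r)=\max\{1-\alpha_n(T):\beta_n(T)\le e^{-nr}\}$.*

*(a) For every real $r$,*
$$\lim_{n\to\infty}s_n(r)^{1/n}=\min_i\ \min_{G\in\mathcal M_{1+l}}e^{-\theta r}\big\|\rho_i^{1/2}\sigma_G^{-1}\rho_i^{1/2}\big\|_{1/(1-\theta)} .$$

*(b) The Stein exponent is*
$$D_*=\min_i\ \inf_{G:\,\theta>0}D\big(\rho_i\,\big\|\,\sigma_G^{1/\theta}\big).$$
*More precisely, $s_n(r)\to1$ exponentially if $r<D_*$, and $s_n(r)\to0$ exponentially if $r>D_*$.*

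These are exact variational formulas that involve no tensor powers. We do not claim an efficient algorithm for evaluating them. Section 6 shows that the standard geometric means do not suffice in these formulas, and that the bounds of [FMVW] can be strict even for a qubit.

The main idea is that the values $G(A)$ describe the polynomial hull of a union of ellipsoids. The error exponents are then read off from the geometry of this hull.

### 1.3 Classical tools

Inner products are linear in the second variable, and $\mathbb T$ carries normalized arc length. For compact $K\subset\mathbb C^N$, write $\|p\|_K=\max_K|p|$. The polynomial hull of $K$ is
$$\widehat K=\{z:|p(z)|\le\|p\|_K\text{ for all polynomials }p\}.$$
We use the following results.

* **Wiener–Masani** [WM]. If $W:\mathbb T\to\mathbb P_d$ is measurable and $W,W^{-1}$ are bounded, then $W=F^*F$ a.e. for a matrix function $F$ with $F,F^{-1}\in H^\infty$.
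* **Poletsky** [Po]. Let $\psi\ge0$ be continuous on $\mathbb C^N$. Then $z\mapsto\inf_f\int_{\mathbb T}\psi\circ f$ is plurisubharmonic, where $f$ ranges over $\mathbb C^N$-valued maps holomorphic near the closed disc with $f(0)=z$.
* **Hulls** [Hö, Theorem 4.3.4]. If $u$ is plurisubharmonic on $\mathbb C^N$, then $u\le\sup_Ku$ on $\widehat K$.
* **Shilov's idempotent theorem** [Ga, Chapter III]. In a commutative unital Banach algebra, the indicator of each open and closed subset of the character space is the Gelfand transform of an element.
* **Fan's minimax theorem** [Fa]. Let $X$ be compact Hausdorff and $Y$ convex. Let $f(x,y)$ be continuous in $x$ and concave in $y$. Suppose that for all $x_0,x_1\in X$ and $t\in[0,1]$ some $x$ satisfies $f(x,\cdot)\le(1-t)f(x_0,\cdot)+tf(x_1,\cdot)$. Then $\min_x\sup_yf=\sup_y\min_xf$.

## 2. Elementary properties of means

By unitary covariance, a multiplicative map is defined on every finite-dimensional Hilbert space. We will use the space $M_d$ of matrices with the Hilbert–Schmidt inner product, and the operators $\mathsf L_AX=AX$ and $\mathsf R_BX=XB$ on it.

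**Lemma 2.1.** *Let $G,H\in\mathcal M_m$.*

*(a) There is a probability vector $w$, depending continuously on $G$, such that $G(A)=\prod_jA_j^{w_j}$ for commuting $A_j$. Moreover $G(t_1A_1,\dots,t_mA_m)=\big(\prod_jt_j^{w_j}\big)G(A)$ for all $A$ and all $t_j>0$.*

*(b) $G(A)^{\otimes n}\le S_n(A)$.*

*(c) $\mathcal M_m$ is compact and metrizable.*

*(d) $t\mapsto G\#_tH$ is a path in $\mathcal M_m$, and*
$$(G\#_tH)(A)^{-1}\le(1-t)G(A)^{-1}+tH(A)^{-1}.\tag{2.1}$$

*(e) $\bar G\in\mathcal M_m$, and $G(\mathsf L_{A_1}\mathsf R_{B_1},\dots,\mathsf L_{A_m}\mathsf R_{B_m})=\mathsf L_{G(A)}\mathsf R_{\bar G(B)}$.*

*Proof.* (a) On scalars, $G$ is a monotone homomorphism $(0,\infty)^m\to(0,\infty)$. It is homogeneous of degree one by congruence invariance, so it equals $\prod t_j^{w_j}$. Diagonalizing gives the first formula, and tensoring with scalars gives the second.

(b) With $S=S_n(A)$, we have $G(A)^{\otimes n}=G(A^{\otimes n})\le G(S,\dots,S)=S$.

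(c) If $aI\le A_j\le bI$ for all $j$, then $aI\le G(A)\le bI$. The axioms are closed conditions, so Tychonoff's theorem gives compactness. If $e^{-\varepsilon}A\le B\le e^\varepsilon A$, the same inequalities hold between $G(A)$ and $G(B)$. Hence the topology is determined by countably many tuples.

(d) The mean $\#_t$ is itself multiplicative and is continuous in $t$. Inequality (2.1) is the harmonic–geometric mean inequality.

(e) The axioms are invariant under transposition. Under $M_d\cong\mathbb C^d\otimes\mathbb C^d$ we have $\mathsf L_A\mathsf R_B=A\otimes B^{\mathsf T}$. ∎

**Lemma 2.2.** *The Szegő mean $G_c$ is well defined and belongs to $\mathcal M_m$. With $f$ ranging over maps holomorphic near the closed disc,*
$$\langle z,G_c(A)^{-1}z\rangle=\inf_{f(0)=z}\int_{\mathbb T}\big\langle f(\zeta),A_{c(\bar\zeta)}^{-1}f(\zeta)\big\rangle.\tag{2.2}$$

*Proof.* If $f\in H^2(\mathbb C^d)$ and $f(0)=z$, then $\int\|Ff\|^2\ge\|F(0)z\|^2$. Equality holds for $f=F^{-1}F(0)z$. Approximating by Taylor polynomials, we obtain
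$$\langle z,G_c(A)z\rangle=\inf_{f(0)=z}\int_{\mathbb T}\langle f(\zeta),A_{c(\zeta)}f(\zeta)\rangle.\tag{2.3}$$
So $G_c(A)$ is independent of the choice of $F$, and it is monotone in $A$. The other axioms follow by using the factors $FX$, $F_1\oplus F_2$ and $F_1\otimes F_2$.

The holomorphic function $\tilde F(\zeta)=(F(\bar\zeta)^*)^{-1}$ satisfies $\tilde F^*\tilde F=A_{c(\bar\zeta)}^{-1}$ on $\mathbb T$, and $\tilde F(0)^*\tilde F(0)=G_c(A)^{-1}$. Applying (2.3) to this factorization gives (2.2). ∎

Let $\mathcal S_m\subset\mathcal M_m$ be the closure of the set of Szegő means. It is compact.

## 3. Polynomial hulls and the proofs of Theorems A and B

Let $V$ be a finite-dimensional Hilbert space. For positive semidefinite operators $C,A_1,\dots,A_m$ on $V$, put
$$E(C)=\{C^{1/2}x:\|x\|\le1\}=\{z:zz^*\le C\},\qquad K(A)=\bigcup_jE(A_j).$$
If $C$ is invertible, then $E(C)=\{z:\langle z,C^{-1}z\rangle\le1\}$. We write $\widehat K(A)$ for the hull of $K(A)$.

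Every homogeneous polynomial of degree $n$ has the form $p_\xi(z)=\langle\xi,z^{\otimes n}\rangle$ for a unique symmetric tensor $\xi\in V^{\otimes n}$. Let $N_n\le(n+1)^{\dim V}$ be the dimension of the symmetric subspace. Then
$$\|p_\xi\|_{E(C)}^2\le\langle\xi,C^{\otimes n}\xi\rangle\le N_n\|p_\xi\|_{E(C)}^2.\tag{3.1}$$
The first inequality holds because $(zz^*)^{\otimes n}\le C^{\otimes n}$ for $z\in E(C)$. The second holds because the average of $(xx^*)^{\otimes n}$ over the unit sphere is $N_n^{-1}$ times the symmetric projection.

Membership in the hull of $K=K(A)$ can be tested with homogeneous polynomials alone. Indeed, $K$ is invariant under $z\mapsto e^{it}z$, so each homogeneous part of a polynomial $p$ is bounded on $K$ by $\|p\|_K$. A point $z$ passing the homogeneous test therefore satisfies $|p(z)|\le(1+\deg p)\|p\|_K$. Applying this to powers of $p$ removes the factor.

**Lemma 3.1.** *If $C\ge 0$ and $C^{\otimes n}\le S_n(A)$ for all $n$, then $E(C)\subset\widehat K(A)$.*

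*Proof.* By (3.1), $\|p\|_{E(C)}^2\le mN_n\|p\|_{K(A)}^2$ for homogeneous $p$ of degree $n$. Apply this to $p^s$, take $s$-th roots, and let $s\to\infty$. ∎

**Proposition 3.2.** *For positive definite $A_1,\dots,A_m$, the function*
$$u_A(z)=\min_{G\in\mathcal S_m}\langle z,G(A)^{-1}z\rangle$$
*is plurisubharmonic, and*
$$\widehat K(A)=\{u_A\le1\}=\bigcup_{G\in\mathcal S_m}E(G(A)).$$

*Proof.* Take the infimum over $c$ in (2.2) and exchange the two infima. For fixed $f$, the best colouring picks a minimizing index at each point of the circle. Hence
$$u_A(z)=\inf_{f(0)=z}\int_{\mathbb T}\min_j\langle f,A_j^{-1}f\rangle .$$
By Poletsky's theorem, $u_A$ is plurisubharmonic. Constant maps $f$ show that $u_A\le1$ on $K(A)$, so $u_A\le1$ on $\widehat K(A)$. The reverse inclusion follows from Lemmas 2.1(b) and 3.1. ∎

**Lemma 3.3.** *Let $A\in\mathbb P_d^m$ and $C\ge0$ satisfy $C^{\otimes n}\le S_n(A)$ for all $n$. For every state $\tau$ there is $H\in\mathcal S_m$ with*
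$$\operatorname{Tr}\tau\,C^{1/2}H(A)^{-1}C^{1/2}\le1.$$

*Proof.* On $V=M_d$ we have $\mathsf L_C^{\otimes n}\le S_n(\mathsf L_A)$. The point $z=C^{1/2}\tau^{1/2}$ lies in $E(\mathsf L_C)$. By Lemma 3.1 and Proposition 3.2, it lies in $E(H(\mathsf L_A))=E(\mathsf L_{H(A)})$ for some $H\in\mathcal S_m$. This is the assertion. ∎

**Proof of Theorem A.** Lemmas 2.1 and 2.2 give (3)⇒(1)⇒(2). Assume (2).

Every multiplicative map satisfies $G(1,\dots,1)=1$. Splitting off the antisymmetric line in $(\mathbb C^d)^{\otimes d}$ shows that it also satisfies
$$\det G(A)=G(\det A_1,\dots,\det A_m).\tag{3.2}$$

Take finitely many tuples, of any sizes, and form their direct sum. Add one scalar block so that the resulting tuple $A\in\mathbb P_d^m$ has $\det A_j=1$ for all $j$. Put $C=G(A)$. By (2),
$$C^{\otimes n}=G(A^{\otimes n})\le S_n(A).$$
Lemma 3.3 with $\tau=I/d$ gives $H\in\mathcal S_m$ such that the positive matrix $C^{1/2}H(A)^{-1}C^{1/2}$ has trace at most $d$. By (3.2) for $G$ and for $H$, its determinant is $1$. The equality case of the arithmetic–geometric mean inequality forces it to be $I$.

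Thus $H(A)=G(A)$, so $H$ and $G$ agree on each of the given tuples. Since $\mathcal S_m$ is compact, $G\in\mathcal S_m$. Metrizability gives a sequence of Szegő means converging to $G$. ∎

From now on we use $\mathcal S_m=\mathcal M_m$ in Proposition 3.2 and Lemma 3.3.

**Proof of Theorem B.** Taking $T$ of rank one gives (1)⇒(2). For (2)⇒(1), pair (2) with $T^{\otimes s}$, take $s$-th roots, and let $s\to\infty$. Lemma 2.1(b) gives (3)⇒(2).

Assume (2), and put $f(G,\tau)=\operatorname{Tr}\tau\,C^{1/2}G(A)^{-1}C^{1/2}$ for $G\in\mathcal M_m$ and states $\tau$. By (2.1), Fan's theorem applies. Together with Lemma 3.3 it gives
$$\min_G\big\|C^{1/2}G(A)^{-1}C^{1/2}\big\|_\infty=\sup_\tau\min_Gf(G,\tau)\le1 .$$
This is (3). ∎

## 4. The mountain-pass theorem

We first reduce hypothesis testing to a quadratic problem. For $P,P'\ge0$, let
$$\operatorname{err}(P,P')=\min_{0\le T\le I}\big[\operatorname{Tr}P(I-T)+\operatorname{Tr}P'T\big],$$
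$$\kappa(P,P')=\min_{X+Y=I}\big[\operatorname{Tr}X^*PX+\operatorname{Tr}YP'Y^*\big].$$
The next lemma is known. The lower bound goes back to [NS], and Cheng and Liu [CL] prove the upper bound with constant $2$. We include a short proof with constant $3$.

**Lemma 4.1.** $\kappa\le\operatorname{err}\le3\kappa$.

*Proof.* For the first inequality take $Y=T$, and use $T^2\le T$ and $(I-T)^2\le I-T$.

For the second, let $X,Y$ attain $\kappa$. Since $P\le2X^*PX+2Y^*PY$ and $P'\le2XP'X^*+2YP'Y^*$, we have
$$\operatorname{err}(P,P')\le2\kappa+2\operatorname{err}(Y^*PY,XP'X^*).$$
The Powers–Størmer inequality gives $\operatorname{err}(B,B')\le\|B^{1/2}B'^{1/2}\|_1$ for $B,B'\ge0$. As $X$ and $Y$ commute,
$$\operatorname{err}(Y^*PY,XP'X^*)\le\|P^{1/2}YXP'^{1/2}\|_1\le\|P^{1/2}X\|_2\,\|YP'^{1/2}\|_2\le\kappa/2 .\qquad∎$$

Now let $A_1,\dots,A_m\ge0$ act on $V$, let $1\le k<m$, and let $v\in V\setminus\{0\}$. Write $A'=(A_1,\dots,A_k)$ and $A''=(A_{k+1},\dots,A_m)$. Define
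$$\kappa_n=\min\big\{\langle\xi,S_n(A')\xi\rangle+\langle\eta,S_n(A'')\eta\rangle:\ \xi+\eta=v^{\otimes n}\big\}.$$
For positive definite $A_j$, put
$$\Lambda_v(A)=\sup_\gamma\min_t\langle v,\gamma_t(A)v\rangle,$$
where $\gamma$ runs over crossing paths in $\mathcal M_m$. In general, put $\Lambda_v(A)=\lim_{\varepsilon\downarrow0}\Lambda_v(A+\varepsilon I)$. By monotonicity and homogeneity, the limit exists and the two definitions agree in the definite case.

**Theorem 4.2.** $\displaystyle\lim_{n\to\infty}\kappa_n^{1/n}=\Lambda_v(A)$.

*Proof.* Put
$$\varphi(z)=\langle v,z\rangle,\qquad \Pi=\{\varphi=1\},\qquad K=K(A),\qquad Z=\widehat K\cap\Pi .$$
Say that $(A,v)$ *splits* if $Z$ is covered by two disjoint relatively open sets $O',O''\subset\Pi$ such that
$$K(A')\cap\Pi\subset O',\qquad K(A'')\cap\Pi\subset O''.$$
Empty sets are allowed. Steps 1 and 2 relate splitting to $\kappa_n$, and Step 3 relates it to $\Lambda_v$.

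**Step 1. If $(A,v)$ splits, then $\kappa_n=O(N_n)$.**

Let $\mathcal B$ consist of the formal series $h=\sum_{s\ge0}h_s$, where $h_s$ is the restriction to $\widehat K$ of a homogeneous polynomial of degree $s$, and
$$\|h\|=\sum_s\|h_s\|_K<\infty .$$
With the Cauchy product, $\mathcal B$ is a commutative unital Banach algebra generated by the linear forms.

Evaluation at a point of $\widehat K$ is a character. Conversely, a character acts on linear forms, hence on all polynomials, as evaluation at some $z\in V$. Characters are contractive, so $|p(z)|\le\|p\|_K$ for homogeneous $p$, and $z\in\widehat K$. Thus the character space of $\mathcal B$ is $\widehat K$.

The quotient of $\mathcal B$ by the closed ideal generated by $1-\varphi$ has character space $Z$. Shilov's theorem therefore gives $h\in\mathcal B$ with
$$h=0\text{ on }Z\cap O',\qquad h=1\text{ on }Z\cap O''.$$
(If $Z$ is empty, take $h=0$.) Choose homogeneous polynomials representing the $h_s$, and define
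$$p=\sum_{s\le n}h_s\varphi^{n-s},\qquad q=\varphi^n-p=\sum_{s\le n}(1-h)_s\varphi^{n-s}.$$
Both are homogeneous of degree $n$.

Let $z\in K(A')$. If $|\varphi(z)|\le1$, then $|p(z)|\le\|h\|$. If $|\varphi(z)|>1$, then $z/\varphi(z)\in K(A')\cap\Pi$, so $\sum_sh_s(z)\varphi(z)^{-s}=0$. In that case too,
$$|p(z)|=\Big|\sum_{s>n}h_s(z)\varphi(z)^{n-s}\Big|\le\|h\|.$$
In the same way, $|q|\le\|1-h\|$ on $K(A'')$. Write $p=p_\xi$ and $q=p_\eta$. Then $\xi+\eta=v^{\otimes n}$, and (3.1) gives
$$\kappa_n\le mN_n\big(\|h\|^2+\|1-h\|^2\big).$$

**Step 2. If $(A,v)$ does not split, then $\liminf\kappa_n^{1/n}\ge1$.**

Let $\xi,\eta$ attain $\kappa_n$. We may take them symmetric, since the symmetric projection commutes with each $A_j^{\otimes n}$. With $p=p_\xi$ and $q=p_\eta$, (3.1) gives
$$p+q=\varphi^n,\qquad\|p\|_{K(A')}\le\sqrt{\kappa_n},\qquad\|q\|_{K(A'')}\le\sqrt{\kappa_n}.\tag{4.1}$$
The increments of $p$ and $q$ in directions parallel to $\Pi$ differ only in sign. We show that they are therefore small on the hull.

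For nonempty $J\subset\{1,\dots,m\}$, put
$$K_J=\bigcup_{j\in J}E(A_j),\qquad W_J=\bigcap_{j\in J}\operatorname{ran}A_j,\qquad Z_J=\widehat{K_J}\cap W_J\cap\Pi.$$
(When all $A_j$ are invertible, only $J=\{1,\dots,m\}$ is needed.)

The compact sets $Z_J\subset Z$ cover $Z$. To see this, take $z\in Z$ and let $J=\{j:z\in\operatorname{ran}A_j\}$. There is a product $g$ of linear forms that vanishes on $\operatorname{ran}A_j$ for all $j\notin J$ and has $g(z)\ne0$. Since $z\in\widehat K$, the set $J$ is nonempty. For every polynomial $f$,
$$|g(z)|\,|f(z)|^s\le\|g\|_K\,\|f\|_{K_J}^s .$$
Taking $s$-th roots and letting $s\to\infty$ shows that $z\in Z_J$.

Fix $\lambda>1$. Choose $\delta>0$ so that, for each $j$, all $y\in\operatorname{ran}A_j$ with $\|y\|<\delta$ lie in $(\lambda-1)E(A_j)$. Call $z,z'\in Z$ *adjacent* if they lie in a common $Z_J$ and $\|z-z'\|<\delta$.

For such a pair put $y=z'-z$. Then $\varphi(y)=0$ and $K_J+y\subset\lambda K_J$. By (4.1), as polynomials in $x$,
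$$p(x+y)-p(x)=q(x)-q(x+y).$$
On $E(A_j)$ with $j\in J$, estimate the left side if $j\le k$ and the right side if $j>k$. This shows that the polynomial is bounded by $2\lambda^n\sqrt{\kappa_n}$ on $K_J$, and hence on $\widehat{K_J}$. Therefore
$$|p(z')-p(z)|\le2\lambda^n\sqrt{\kappa_n}\qquad\text{for adjacent }z,z'.\tag{4.2}$$

There are finitely many sets $Z_J$, and they are closed. So each $z\in Z$ is adjacent to all sufficiently close points of $Z$. The classes of the equivalence relation generated by adjacency are thus open in $Z$. Hence they are finite in number and compact.

Some class meets both $K(A')$ and $K(A'')$, since otherwise $(A,v)$ would split. So there is a chain $z_0,\dots,z_L$ of successively adjacent points with $z_0\in K(A')$ and $z_L\in K(A'')$. The chain does not depend on $n$. By (4.1) and (4.2),
$$1=|p(z_L)+q(z_L)|\le(2+2L\lambda^n)\sqrt{\kappa_n}.$$
Hence $\liminf\kappa_n^{1/n}\ge\lambda^{-2}$. Let $\lambda\downarrow1$.

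**Step 3. The pair $(A,v)$ splits if $\Lambda_v(A)<1$, and does not split if $\Lambda_v(A)>1$.**

Suppose first that the $A_j$ are positive definite, and write $Q(G)=\langle v,G(A)v\rangle$.

If $\Lambda_v(A)>1$, choose a crossing path with $Q(\gamma_t)>1$ for all $t$. Put $z_t=\gamma_t(A)v/Q(\gamma_t)$. Then
$$\varphi(z_t)=1,\qquad\langle z_t,\gamma_t(A)^{-1}z_t\rangle=1/Q(\gamma_t)<1 .$$
By Proposition 3.2, $t\mapsto z_t$ is a path in $Z$ from $K(A')$ to $K(A'')$. So $(A,v)$ does not split.

If $\Lambda_v(A)<1$, choose $\lambda>1$ with $\Lambda_v(A)<1/\lambda$. Put
$$\mathcal U=\{G\in\mathcal M_m:Q(G)>1/\lambda\},\qquad O(G)=\{z\in\Pi:\langle z,G(A)^{-1}z\rangle<\lambda\}.$$
For $z\in\Pi$, the Cauchy–Schwarz inequality gives $1\le Q(G)\langle z,G(A)^{-1}z\rangle$. Thus $O(G)\neq\emptyset$ implies $G\in\mathcal U$. If $z\in O(G)\cap O(H)$, then (2.1) shows that $z\in O(G\#_tH)$ for every $t$. In that case $G$ and $H$ lie in the same path component of $\mathcal U$.

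Let $\mathcal U'$ be the union of the path components of $\mathcal U$ that contain some $\pi_i$ with $i\le k$. No $\pi_j$ with $j>k$ lies in $\mathcal U'$, because $\Lambda_v(A)<1/\lambda$. The open sets
$$O'=\bigcup_{G\in\mathcal U'}O(G),\qquad O''=\bigcup_{G\in\mathcal U\setminus\mathcal U'}O(G)$$
are disjoint, and they cover $Z$ by Proposition 3.2. Since $E(A_j)\cap\Pi\subset O(\pi_j)$, they give a splitting.

Now let the $A_j$ be semidefinite. As $\varepsilon\downarrow0$, the compact sets $E(A_j+\varepsilon I)$ decrease to $E(A_j)$. Hence $\|f\|_{K(A+\varepsilon I)}\downarrow\|f\|_{K(A)}$ for every polynomial $f$, and $\widehat K(A+\varepsilon I)$ decreases to $\widehat K(A)$. By compactness, $(A,v)$ splits if and only if $(A+\varepsilon I,v)$ splits for all small $\varepsilon$. The claim now follows from the definite case.

**Conclusion.** Replacing $v$ by $tv$, with $t>0$, multiplies both $\kappa_n^{1/n}$ and $\Lambda_v(A)$ by $t^2$. If $t^{-2}>\Lambda_v(A)$, Steps 1 and 3 give $\limsup\kappa_n^{1/n}\le t^{-2}$. If $t^{-2}<\Lambda_v(A)$, Steps 2 and 3 give $\liminf\kappa_n^{1/n}\ge t^{-2}$. ∎

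**Proof of Theorem C.** Take $V=M_d$, $v=I$, and
$$A=(\mathsf L_{\rho_1},\dots,\mathsf L_{\rho_k},\mathsf R_{\sigma_1},\dots,\mathsf R_{\sigma_l}).$$
Then $\kappa_n=\kappa(S_n(\rho),S_n(\sigma))$. By Lemma 4.1, this is comparable to $\min_T[\alpha_n(T)+\beta_n(T)]$, with constants independent of $n$. By Lemma 2.1(e), $\Lambda_I(A)=\Lambda(\rho,\sigma)$. Theorem 4.2 gives the first assertion. The second is the first applied to $e^a\rho$ and $e^b\sigma$. ∎

**Remark.** Theorem C extends to compact sets of positive definite states, with $\Lambda$ replaced by its supremum over finite subfamilies. Indeed, for every $\varepsilon>0$ such a set has a finite subfamily such that each state is at most $e^\varepsilon$ times one of its members. Passing to this subfamily changes the errors by a factor of at most $e^{n\varepsilon}$.

## 5. Proof of Theorem D

### Part (a)

Tests for the individual $\rho_i$ can be averaged, losing only a factor $k$ in $s_n$. So we may assume that $\rho$ is a single state. Replacing $\sigma$ by $e^r\sigma$ multiplies $\sigma_G$ by $e^{\theta r}$. So we may also assume $r=0$, with the $\sigma_j$ no longer normalized. Put
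$$B_G=\rho^{1/2}\sigma_G^{-1}\rho^{1/2},\qquad\mu=\min_G\|B_G\|_{1/(1-\theta)},\qquad S=S_n(\sigma).$$

**Upper bound.** Let $T$ be a test with $\beta_n(T)\le1$, and fix $G$. If $\theta=0$, then $\sigma_G=I$, and $\operatorname{Tr}\rho^{\otimes n}T\le1=\|B_G\|_1^n$.

If $\theta>0$, monotonicity gives $\sigma_G^{\otimes n}\le G(I,S,\dots,S)=S^\theta$. Hansen's operator Jensen inequality then gives
$$T^{1/2}\sigma_G^{\otimes n}T^{1/2}\le(T^{1/2}ST^{1/2})^\theta .$$
By Hölder's inequality,
$$\operatorname{Tr}\rho^{\otimes n}T\le\|B_G\|_{1/(1-\theta)}^n\,\big\|T^{1/2}\sigma_G^{\otimes n}T^{1/2}\big\|_{1/\theta}\le\|B_G\|_{1/(1-\theta)}^n(\operatorname{Tr}ST)^\theta .$$
Since $\operatorname{Tr}ST\le l$, we get $s_n\le l\mu^n$.

**Lower bound.** For a positive definite state $\tau$, let
$$z_\tau=\rho^{1/2}\tau^{1/2}\in M_d,\qquad A_\tau=(\mathsf R_\tau,\mathsf L_{\sigma_1},\dots,\mathsf L_{\sigma_l}).$$
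By Lemma 2.1, $G(A_\tau)=\mathsf L_{\sigma_G}\mathsf R_{\tau^{1-\theta}}$. Hence
$$f(G,\tau):=\langle z_\tau,G(A_\tau)^{-1}z_\tau\rangle=\operatorname{Tr}\tau^\theta B_G .$$
The last expression is concave in $\tau$, and its supremum over $\tau$ is $\|B_G\|_{1/(1-\theta)}$. By (2.1), the middle expression satisfies Fan's condition in $G$. Therefore
$$\sup_\tau u_{A_\tau}(z_\tau)=\sup_\tau\min_Gf(G,\tau)=\mu .$$

Fix $0<\lambda<\mu$, and choose $\tau$ with $u_{A_\tau}(z_\tau)>\lambda$. Write $z=z_\tau$ and $K=K(A_\tau)$. By Proposition 3.2, $z/\sqrt\lambda\notin\widehat K$. So some homogeneous polynomial $p$ of degree $s\ge1$ satisfies $\|p\|_K=1$ and $|p(z)|^2>\lambda^s$.

Choose a linear form $g$ with $\|g\|_K=1$ and $g(z)\ne0$. Write $n=as+b$ with $0\le b<s$. Let $X\in M_d^{\otimes n}$ be the symmetric tensor representing $p^ag^b/\sqrt{(l+1)N_n}$. By (3.1), for large $n$,
$$\operatorname{Tr}\tau^{\otimes n}X^*X+\operatorname{Tr}SXX^*\le1,\qquad|\operatorname{Tr}X^*z^{\otimes n}|^2\ge2\lambda^n .$$
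Put $Y=X(I+X^*X)^{-1/2}$ and $T=YY^*$. Then $0\le T\le I$ and $T\le XX^*$, so $\beta_n(T)\le1$. By the Cauchy–Schwarz inequality,
$$
\begin{aligned}
2\lambda^n&\le\big|\operatorname{Tr}\,(\tau^{1/2})^{\otimes n}(I+X^*X)^{1/2}\,Y^*(\rho^{1/2})^{\otimes n}\big|^2\\
&\le\operatorname{Tr}\big[\tau^{\otimes n}(I+X^*X)\big]\,\operatorname{Tr}\big[\rho^{\otimes n}T\big]\ \le\ 2\operatorname{Tr}\rho^{\otimes n}T .
\end{aligned}
$$
Thus $s_n\ge\lambda^n$ for large $n$. This proves (a).

### Part (b)

**The case $r>D_*$.** Choose $i$ and $G$ such that $C=\sigma_G^{1/\theta}$ satisfies $D(\rho_i\|C)<r$. For $0<t<\theta$, the mean $H=\pi_1\#_{t/\theta}G$ has $\theta(H)=t$ and $\sigma_H=C^t$. The sandwiched Rényi divergence tends to the relative entropy at order one [MDSFT], which means that
$$\log\|\rho_i^{1/2}C^{-t}\rho_i^{1/2}\|_{1/(1-t)}=tD(\rho_i\|C)+o(t).$$
Taking $t$ small shows that the limit in (a) is less than $1$.

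**The case $r<D_*$.** Fix $i$. We show that $\Lambda(\rho_i,e^r\sigma)<1$.

Choose $a>0$ with $aI\le\sigma_j\le I$ for all $j$. For every $G$ with $\theta>0$ we have $a^\theta I\le\sigma_{\bar G}\le I$. So $C=\sigma_{\bar G}^{1/\theta}$ satisfies $aI\le C\le I$. Expanding in eigenbases of $\rho_i$ and $C$ gives
$$\operatorname{Tr}\rho_i^{1-\theta}C^\theta=1-\theta D(\rho_i\|C)+O(\theta^2)$$
as $\theta\downarrow0$, with a constant depending only on $\rho_i$ and $a$. Hence, uniformly in $G$,
$$e^{\theta r}\operatorname{Tr}\rho_i^{1-\theta}\sigma_{\bar G}\le1-\theta(D_*-r)+O(\theta^2).\tag{5.1}$$
Fix a small $\theta_0\in(0,1)$ for which the right side is less than $1$.

On $\{G:\theta(G)=\theta_0\}$, the function $Q$ associated with $(\rho_i+\varepsilon I,\ e^r\sigma+\varepsilon I)$ converges uniformly to the left side of (5.1) as $\varepsilon\downarrow0$. Along any crossing path, $\theta$ moves continuously from $0$ to $1$, so it takes the value $\theta_0$. Therefore $\Lambda(\rho_i,e^r\sigma)<1$.

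By Theorem C, there is $b>0$ such that for large $n$ there are tests $T_1,\dots,T_k$ with
$$\operatorname{Tr}\rho_i^{\otimes n}(I-T_i)\le e^{-nb},\qquad\beta_n(T_i)\le e^{-n(r+b)}.$$
Put $W=\sum_iT_i$, $\delta=e^{-nb/2}$ and $T=W(W+\delta I)^{-1}$. Then $T\le W/\delta$, and for each $i$,
$$I-T=\delta(W+\delta I)^{-1}\le\delta(T_i+\delta I)^{-1}\le I-T_i+\delta I.$$
For large $n$ this gives $\beta_n(T)\le e^{-nr}$ and $\alpha_n(T)\le2e^{-nb/2}$. ∎

## 6. The standard means do not suffice

Every limit of iterated two-variable geometric means sends real matrices to real matrices. This includes the Ando–Li–Mathias and Karcher means. The next result shows that $\mathcal M_3$ is strictly larger. Let
$$Y=\begin{pmatrix}0&-i\\ i&0\end{pmatrix}.$$

**Proposition 6.1.** *If $B_1,B_2,B_3\in\mathbb P_2$ are real and linearly independent, then $G(B)$ is non-real for some $G\in\mathcal M_3$.*

*Proof.* Rescale so that $\det B_j=1$, and suppose that every $G(B)$ is real. Then $\mathcal C=\{G(B)^{-1}:G\in\mathcal M_3\}$ lies in the hyperbolic plane $\mathbb H$ of real positive definite matrices of determinant one.

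The set $\mathcal C$ is closed under $\#_t$, so it is geodesically convex. It contains the three matrices $B_j^{-1}$. These are the adjugates of the $B_j$, so they are linearly independent and do not lie on one geodesic. Hence $\mathcal C$ has nonempty interior in $\mathbb H$.

Every $C\in\mathbb H$ satisfies $C\ge Y$, because $C-Y$ has positive trace and zero determinant. The plane $\mathbb H$ is parametrized by
$$C_\zeta=\frac1y\begin{pmatrix}|\zeta|^2&-x\\-x&1\end{pmatrix},\qquad\zeta=x+iy,\quad y>0 .$$
For $z=(1,\zeta)$ we have $\langle z,C_\zeta z\rangle=2y=\langle z,Yz\rangle$. It follows that $u_B(z)=\langle z,Yz\rangle$ whenever $z$ is a multiple of $(1,\zeta)$ with $C_\zeta\in\mathcal C$. These $z$ include a nonempty open subset of $\mathbb C^2$. Since $Y$ has a negative eigenvalue, this contradicts the plurisubharmonicity of $u_B$. ∎

**Corollary 6.2.** *Let $\sigma_1,\sigma_2\in\mathbb P_2$ be real non-commuting states with the same determinant. Let $\rho=(I+sY)/2$ with $0<s<1$. Then $D_0=D(\rho\|\sigma_1\#_t\sigma_2)$ does not depend on $t\in[0,1]$, and the Stein exponent of $\rho$ against $\{\sigma_1,\sigma_2\}$ is strictly less than $D_0$.*

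*Proof.* By (3.2), $\det\sigma_G^{1/\theta}=\det\sigma_1$. Hence
$$D(\rho\|\sigma_G^{1/\theta})=\operatorname{Tr}\rho\log\rho-\tfrac12\log\det\sigma_1-\frac{s}{2\theta}\operatorname{Tr}Y\log\sigma_G .$$
The last trace vanishes exactly when $\sigma_G$ is real. In particular it vanishes for $\sigma_G=\sigma_1\#_t\sigma_2$.

The matrices $I,\sigma_1,\sigma_2$ are linearly independent. By Proposition 6.1 some $\sigma_G$ is non-real, and then necessarily $\theta>0$. Replacing $G$ by $\bar G$ reverses the sign of the last trace. So one of $G,\bar G$ gives a value below $D_0$, and Theorem D(b) applies. ∎

In this example, the bounds of [FMVW] compare $\rho$ with the matrices $\sigma_1\#_t\sigma_2$. For $D_*<r<D_0$, their upper bound on the direct exponent is positive and their lower bound on the strong converse exponent is zero. By Theorem D, the true direct exponent is zero and the true strong converse exponent is positive. Thus both bounds, whose sharpness was left open in [FMVW], can be strict.

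## References

[AH] T. Ando, F. Hiai, Log majorization and complementary Golden–Thompson type inequalities, *Linear Algebra Appl.* 197/198 (1994).

[ALM] T. Ando, C.-K. Li, R. Mathias, Geometric means, *Linear Algebra Appl.* 385 (2004).

[ANSV] K. Audenaert, M. Nussbaum, A. Szkoła, F. Verstraete, Asymptotic error rates in quantum hypothesis testing, *Comm. Math. Phys.* 279 (2008).

[BBH] M. Berta, F. Brandão, C. Hirche, On composite quantum hypothesis testing, *Comm. Math. Phys.* 385 (2021).

[BV] G. Bunth, P. Vrana, Equivariant relative submajorization, arXiv:2108.13217.

[CCRSW] R. Coifman, M. Cwikel, R. Rochberg, Y. Sagher, G. Weiss, A theory of complex interpolation for families of Banach spaces, *Adv. Math.* 43 (1982).

[CL] H.-C. Cheng, P.-C. Liu, Multiple quantum hypothesis testing: one-shot pairwise bounds and sharp asymptotics, arXiv:2606.06246.

[Fa] K. Fan, Minimax theorems, *Proc. Nat. Acad. Sci. USA* 39 (1953).

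[FH] K. Fang, M. Hayashi, Error exponents of quantum state discrimination with composite correlated hypotheses, arXiv:2508.12901.

[FMVW] P. E. Frenkel, M. Mosonyi, P. Vrana, M. Weiner, Error bounds for composite quantum hypothesis testing and a new characterization of the weighted Kubo–Ando geometric means, arXiv:2503.13379.

[Ga] T. W. Gamelin, *Uniform Algebras*, Prentice-Hall, 1969.

[Ha] M. Hayashi, Error exponent in asymmetric quantum hypothesis testing and its application to classical-quantum channel coding, *Phys. Rev. A* 76 (2007).

[Hö] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.

[HP] F. Hiai, D. Petz, The proper formula for relative entropy and its asymptotics in quantum probability, *Comm. Math. Phys.* 143 (1991).

[HSW] F. Hiai, Y. Seo, S. Wada, Ando–Hiai type inequalities for multivariate operator means, arXiv preprint, April 2018.

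[LP] Y. Lim, M. Pálfia, Matrix power means and the Karcher mean, *J. Funct. Anal.* 262 (2012).

[MDSFT] M. Müller-Lennert, F. Dupuis, O. Szehr, S. Fehr, M. Tomamichel, On quantum Rényi entropies: a new generalization and some properties, *J. Math. Phys.* 54 (2013).

[MO] M. Mosonyi, T. Ogawa, Quantum hypothesis testing and the operational interpretation of the quantum Rényi relative entropies, *Comm. Math. Phys.* 334 (2015).

[MSW] M. Mosonyi, Z. Szilágyi, M. Weiner, On the error exponents of binary state discrimination with composite hypotheses, *IEEE Trans. Inform. Theory* 68 (2022).

[NS] M. Nussbaum, A. Szkoła, The Chernoff lower bound for symmetric quantum hypothesis testing, *Ann. Statist.* 37 (2009).

[ON] T. Ogawa, H. Nagaoka, Strong converse and Stein's lemma in quantum hypothesis testing, *IEEE Trans. Inform. Theory* 46 (2000).

[Po] E. A. Poletsky, Plurisubharmonic functions as solutions of variational problems, *Proc. Sympos. Pure Math.* 52, Part 1 (1991).

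[WM] N. Wiener, P. Masani, The prediction theory of multivariate stochastic processes I, II, *Acta Math.* 98 (1957) and 99 (1958).
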